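# Semi-Streaming Depth-First Search in Directed Graphs in $n^{4/9+o(1)}$ Passes

Claude

*Autonomous unpublished manuscript*

## Abstract

A semi-streaming algorithm reads the edges of an $n$-vertex graph several times and keeps $\widetilde O(n)$ words in memory. Depth-first search (DFS) is known to need only about $\sqrt n$ passes in undirected graphs [CFHT20] and in acyclic graphs [GJ26]. For general directed graphs, nothing polynomially better than the trivial $n$ passes was known.

We compute a DFS tree of any directed graph with $\widetilde O(n)$ space and $n^{4/9+o(1)}$ passes. The algorithm builds cycle separators from approximate matchings and a small number of reachability computations. We find the matchings with an accelerated gradient method, preconditioned by a *cluster certificate*. This is a family of vertex sets of near-linear total size that accounts for every edge of the graph.

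## 1 Introduction

In the *semi-streaming model* [FKMSZ05], an algorithm sees the edges of an $n$-vertex graph in an adversarial order and has $\widetilde O(n)=O(n\operatorname{polylog}n)$ words of memory. Its cost is the number of passes over the edges.

We study **depth-first search**: given a directed graph $G$ and a root $r$, output the tree and the visiting order of some execution of DFS from $r$. There is a simple algorithm with $n-1$ passes:

- Keep the visited vertices and the current stack in memory.
- In each pass, find the deepest stack vertex with an unvisited out-neighbor, and move to that neighbor.

Whether $o(n)$ passes suffice was raised as an open problem in [BGK18]. The directed case had earlier been attacked with heuristics in the closely related semi-external model [SAM02]. For undirected graphs, Khan and Mehta [KM19] saved polylogarithmic factors, and Chang, Farach-Colton, Hsu, and Tsai [CFHT20] obtained $\widetilde O(\sqrt n)$ passes. Ghosh and Janfaza [GJ26] recently observed that no nontrivial bound was known for directed graphs, and gave $n^{1/2+o(1)}$ passes for acyclic ones. General directed graphs remained open.

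The usual way to avoid visiting vertices one at a time is divide and conquer, using the following object [AA88, Kao88, AAK90].

**Definition 1 (Separators).** In a directed graph on $N$ vertices, a vertex set is a *separator* if, after its removal, every strongly connected component has at most $N/2$ vertices. A *path separator* is a family of vertex-disjoint directed paths whose union is a separator. A *cycle separator* is a simple directed cycle, or a single vertex, whose vertex set is a separator.

One starts with $N$ one-vertex paths and joins them until a single cycle is left. In undirected graphs, two paths can be joined after a one-pass connectivity computation. In directed graphs, a single join requires reachability, for which the best published bound is $n^{1/3+o(1)}$ passes [HLMT26]. We can therefore afford few individual joins, and must do almost all of them in large batches.

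### 1.1 Our results

Our main result is the first algorithm for directed DFS with a polynomially sublinear number of passes. Its exponent is also below the $1/2$ known for acyclic graphs.

**Theorem 2 (Streaming DFS).** *There is a randomized algorithm that, with high probability, computes a DFS tree of an $n$-vertex directed graph from a given root, together with its visiting order, using $\widetilde O(n)$ space and $n^{4/9+o(1)}$ passes.*

*More generally, suppose that a tree spanning the vertices reachable from a source can be found with high probability in $\widetilde O(n)$ space and $R$ passes. Then DFS takes $\widetilde O((nR)^{1/3}+R)$ passes.*

We count only space and passes, and do not bound the time spent between passes.

Adding a root with an edge to every vertex gives a DFS forest. The back edges of a DFS forest form an inclusion-minimal feedback arc set. Also, the tree path to the first vertex that finishes cannot be extended. Hence we obtain the following.

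**Corollary 3.** *Within the same bounds, we can compute a DFS forest with finishing times, a maximal path from a given vertex, and a vertex order whose backward edges form an inclusion-minimal feedback arc set.*

The batches of joins come from a matching subroutine. In a bipartite graph with weights $w_e\in[0,1]$, the *slack* of an edge $e=uv$ under $y\in\mathbb R^V$ is $s_e(y)=y_u+y_v-w_e$. A *cover* is a vector $y\in[0,1]^V$ under which all slacks are nonnegative. We write $|y|=\sum_v y_v$.

**Theorem 4 (Accelerated matching).** *Given a streamed bipartite multigraph with $N\le 2n$ vertices, $n^{O(1)}$ edges, and weights in $[0,1]$, and given $n^{-O(1)}\le\varepsilon\le1$, we can compute with high probability a matching $M$ and a cover $y$ with $|y|\le w(M)+\varepsilon N$. This uses $\widetilde O(N)$ space and $\widetilde O(\varepsilon^{-1/2})$ passes.*

For comparison, the bipartite matching algorithm of [AJJST22] makes $\widetilde O(1/\varepsilon)$ passes in near-linear space.

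### 1.2 Cluster certificates

The algorithm of Theorem 4 maintains a cover, along with a bound on how an optimal cover can differ from it. Let $\chi_v=1$ on the left side and $\chi_v=-1$ on the right side. For $h\in\mathbb R^V$, $C\subseteq V$, and $p\in\{1,2\}$, define
$$\operatorname{dev}_p(h,C)=\min_{c\in\mathbb R}\sum_{v\in C}|\chi_vh_v-c|^p .$$
Moving by $h$ changes no slack inside $C$ when this quantity is zero.

The algorithm also stores a growing set $H$ of edges. A vector $z\in[0,1]^V$ is *admissible* if $s_e(z)\ge0$ for all $e\in H$. Every cover is admissible, and a statement about all admissible vectors stays true when $H$ grows.

**Definition 5 (Cluster certificate).** An *$(\varepsilon,\Gamma)$-certificate* consists of a cover $y$ and a list of *clusters* $C\subseteq V$ with *scales* $\sigma_C\ge\varepsilon$, such that:

1. Each vertex lies in at most $\Gamma$ clusters.
2. Each edge $e$ is assigned to a cluster $C$ that contains both its endpoints and has $\sigma_C\le\Gamma(\varepsilon+s_e(y))$. The assignment is computable from $e$ and $\widetilde O(N)$ stored words.
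3. Every admissible $z$ satisfies
$$\sum_C\frac{\varepsilon}{\sigma_C}\operatorname{dev}_1(z-y,C)\le\Gamma\bigl(|z|-|y|+\Gamma\varepsilon N\bigr).$$

The left side of Item 3 is nonnegative, so a certificate proves that $y$ is nearly optimal. The edges inside a cluster are read from the stream whenever they are needed. The blocks of the implicit hopsets of [HLMT26] are stored in the same way.

### 1.3 Related work

Our reduction follows the parallel DFS algorithm of Aggarwal, Anderson, and Kao [AAK90], which builds on [AA88, Kao88]. Cycle separators, the use of minimum-cost matching to join paths, and the recursion on components with many descendants are theirs. Their algorithm uses exact matchings and transitive closures. We give a version that needs neither, with full proofs.

Ghaffari, Grunau, and Qu [GGQ23] also switch from batched to individual joins, in a parallel algorithm for undirected graphs. Single-pass DFS is studied in [CTY26]. A DFS tree determines the reachable set, so DFS inherits the lower bound of $\Omega(\log n/\log\log n)$ passes from [GO16].

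The matching algorithm uses several known tools: accelerated gradient descent [Nes13], iterated sampling of the remaining edges [LMSV11], and cycle cancelling in a stream [AJJST22]. Replacing an expander by a star, as our preconditioner effectively does, is familiar from flow algorithms such as [BBLST25].

### Organization

Sections 2 and 3 contain an overview and preliminaries. Section 4 proves Theorem 2, assuming an algorithm for cycle separators. Section 5 derives that algorithm from Theorem 4. Section 6 proves Theorem 4.

## 2 Technical Overview

### 2.1 Joining paths

Suppose that a separator consists of $k$ paths. We call about $k/\log n$ of them *leaders*. Each leader tries to reach the first half of some other path, giving up as few of its own last vertices as possible. This is a minimum-cost perfect matching problem.

By optimality, the vertices given up cannot reach an unused first half. Two components with more than half of the vertices must intersect, so one of these two vertex sets can be dropped from the separator. Either choice makes progress.

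The argument needs exact optimality, but it survives the deletion of $k/\operatorname{polylog}n$ exceptional vertices. We obtain an exact optimum outside such a set by bit scaling, applying Theorem 4 with $\varepsilon\approx k/n$ at each scale. Thus halving $k$ takes $\widetilde O(\sqrt{n/k})$ passes and polylogarithmically many reachability computations.

Once $k\le\kappa$, we join the paths one at a time. The total is $\widetilde O(\sqrt{n/\kappa}+\kappa R)$ passes. For $R=n^{1/3+o(1)}$, the best choice is $\kappa\approx n^{1/9}$.

### 2.2 Accelerating the matching computation

**Using a certificate.** We replace the edge constraints by a smooth penalty. On a cluster of scale $\sigma$, violations of size about $\sigma$ are harmless, because averaging with the current cover repairs them. The penalty therefore only needs curvature about $1/\sigma$ there. Its Hessian is bounded, up to logarithmic factors, by the stored quadratic form $\sum_C\operatorname{dev}_2(\cdot,C)/\sigma_C$.

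By Item 3 of Definition 5, an optimal cover is at squared distance $\widetilde O(N)$ in this form. Adding roughly $\varepsilon$ times the form as a regularizer changes the optimum by only $O(\varepsilon N)$. The resulting problem has condition number $\widetilde O(1/\varepsilon)$, so an accelerated method solves it in $\widetilde O(\varepsilon^{-1/2})$ iterations.

**Building the next certificate.** We sample edges and add a logarithmic barrier that pushes their slacks up. If a sampled edge still has small slack, then, on average, it has small slack under every nearly optimal cover. Hence an expander formed by such edges moves almost rigidly, and can serve as a cluster. These clusters account for a constant fraction of all remaining edges, so $O(\log n)$ samples suffice.

## 3 Preliminaries

Logarithms and the notation $\widetilde O(\cdot)$ refer to the number $n$ of vertices of the input graph, even in smaller subproblems. *With high probability* means with probability $1-n^{-c}$ for any desired constant $c$. We make polynomially many randomized calls and assume that they all succeed. Let $\ell=1+\lfloor\log_2n\rfloor$. Optimization problems on stored data can be solved by exhaustive search within our space bounds.

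**Queries.** A *query* names a vertex set $U$ and asks for one of the following:

- the vertices reachable from a given set in $G[U]$ or in its reverse, with a forest of witnessing paths;
- the strongly connected components (SCCs) of $G[U]$, in topological order.

Queries on disjoint sets can be answered together, by working in the disjoint union of the induced subgraphs.

**Proposition 6 ([HLMT26, Theorem 1] and [GJ26, Theorem 1.3]).** *Exact single-source distances in directed graphs can be computed with high probability in $\widetilde O(n)$ space and $n^{1/3+o(1)}$ passes. Any $R$-pass semi-streaming algorithm for single-source reachability gives an $O(R\log n)$-pass algorithm for the SCCs in topological order.*

Distances yield a reachability tree in one more pass. An ordered list of SCCs can be checked with one pass and two reachability computations, so repetition makes it correct with high probability. Thus a batch of queries on disjoint sets takes $\widetilde O(R)$ passes, and we may take $R=n^{1/3+o(1)}$.

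**Proposition 7 (Accelerated proximal gradient [Nes13, SLB11]).** *Let $f$ be $L$-smooth and $\mu$-strongly convex in a Euclidean norm on $\mathbb R^N$. Let $g$ be closed and convex with domain in $[0,1]^N$. Suppose that $L$, $1/\mu$, the distortion of the norm, and the initial objective gap are $n^{O(1)}$.*

*Then $O(\sqrt{L/\mu}\log n)$ iterations find the minimizer of $f+g$ to any fixed inverse-polynomial accuracy. The method stores $O(1)$ vectors. Each iteration evaluates $\nabla f$ at a point of $[-1,2]^N$ and minimizes $g$ plus a quadratic. Both steps may have sufficiently small inverse-polynomial errors.*

## 4 Streaming Depth-First Search

In this section we prove Theorem 2 from the following lemma, which is proved in Section 5. Fix a parameter $\kappa\ge20\ell$. We count queries separately from ordinary passes.

**Lemma 8 (Cycle separators).** *A cycle separator of a strongly connected induced subgraph with $N$ vertices can be computed with $\widetilde O(N)$ space, $\widetilde O(1+\sqrt{n/\kappa})$ passes, and $\widetilde O(\kappa)$ queries.*

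### 4.1 Splitting an instance along a path

An *instance* is a pair $(U,r)$ in which $r$ reaches all of $G[U]$. Let $P$ be a simple path from $r$ in $G[U]$. For each out-neighbor of $P$ in $U\setminus P$, its *parent* is the last vertex of $P$ with an edge to it. List these out-neighbors as $u_1,u_2,\dots$, placing those with later parents first. The *class* $U_i$ consists of the vertices for which $u_i$ is the first vertex in this list that reaches them in $G[U\setminus P]$.

**Lemma 9.** *Each nonempty class gives an instance $(U_i,u_i)$. Walking down $P$ and then running any DFS of each of these instances, in order, is a DFS of $(U,r)$. The classes and parents can be computed with one pass and $O(\log n)$ queries.*

*Proof.* A path in $G[U\setminus P]$ from $u_i$ to a vertex of $U_i$ stays in $U_i$, since otherwise an earlier $u_j$ would reach its endpoint. After walking down $P$, DFS may try $u_1,u_2,\dots$ in order as it backs up. If $u_i$ is still unvisited when tried, the call at $u_i$ visits exactly $U_i$.

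One pass finds the parents. We find the class indices by simultaneous binary search. Each vertex keeps a dyadic interval containing its index. Within each group of vertices having the same interval, we search from those $u_i$ in the group for which $i$ lies in the lower half. By the first sentence of the proof, this reaches exactly the vertices whose index is in the lower half. The groups are disjoint, so their queries form one batch. ∎

A cycle separator makes the SCCs small, but a class can contain many SCCs. The next lemma makes the classes small as well.

**Lemma 10.** *An instance $(U,r)$ with $N$ vertices can be reduced to instances with at most $0.9N$ vertices each, using $O(\log n)$ applications of Lemmas 8 and 9 and $\operatorname{polylog}n$ further queries.*

*Proof.* Let $\delta=1/(20\ell)$. In iteration $i=0,1,\dots$, let $(W,r_W)$ be the unique remaining instance with more than $0.9N$ vertices. We stop when there is none.

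As in [Coh97], we estimate numbers of descendants by sampling. Take $O(\delta^{-2}\log n)$ random vertices of $W$ and search backwards from each. By Hoeffding's inequality, this estimates the number of descendants of every vertex in $G[W]$ to within $\delta N$. The estimate is constant on each SCC and equals $|W|$ at $r_W$.

Call a vertex *heavy* if its estimate is at least $\theta_i=(0.6+2i\delta)N$. The root is heavy as long as $i\le\ell$. Let $K_i$ be the last heavy SCC in topological order, and let $D_i$ be its set of descendants, including $K_i$. Then $|D_i|>N/2$, and each vertex of $D_i\setminus K_i$ has fewer than $\theta_i+\delta N$ descendants.

Compute a cycle separator $Z$ of $G[K_i]$. Let $P$ go from $r_W$ until it first meets $Z$, and then through all of $Z$ along the cycle. Split $W$ along $P$.

The set $P\cap D_i=P\cap K_i$ is a final segment of $P$. The vertices $u_j$ with parents on this segment come first in the list, and together they reach exactly $D_i\setminus P$ in $G[W\setminus P]$. Hence all other classes avoid $D_i$ and have fewer than $N/2$ vertices. If there is a next iteration, its instance is therefore contained in $D_i\setminus P$.

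A heavy vertex of that iteration has at least $\theta_{i+1}-\delta N=\theta_i+\delta N$ descendants, so it belongs to $K_i$. Thus $K_{i+1}$ is a strongly connected subset of $K_i\setminus Z$, and $|K_{i+1}|\le|K_i|/2$. There are at most $\ell$ iterations. ∎

### 4.2 Proof of Theorem 2

One query finds the vertices reachable from the root. We then apply Lemma 10 recursively, to depth $O(\log n)$. By Lemma 9, the resulting paths and ordered classes determine a DFS tree and its visiting order. They take $O(n)$ words to store.

The instances at one depth are disjoint, so they can run together in $\widetilde O(n)$ space. Each needs $p=\widetilde O(1+\sqrt{n/\kappa})$ ordinary passes and $p'=\widetilde O(\kappa)$ queries. We alternate between $R$ ordinary passes and one batch that answers all pending queries. In each alternation, every unfinished instance either uses $R$ passes or has a query answered. So $p/R+p'+1$ alternations suffice.

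The total is $\widetilde O(\sqrt{n/\kappa}+\kappa R)$ passes. Taking $\kappa=\lceil20\ell+(n/R^2)^{1/3}\rceil$ gives $\widetilde O((nR)^{1/3}+R)$. For $R=n^{1/3+o(1)}$, this is $n^{4/9+o(1)}$. ∎

## 5 Cycle Separator Construction

We now prove Lemma 8. Throughout this section, $G'$ is a strongly connected induced subgraph with $N$ vertices. A superset of a separator is a separator, and one query tests whether a given set is a separator.

### 5.1 Joining two paths

Both kinds of joins rest on the following observation from [Kao88, AAK90].

**Lemma 11.** *Let $Z$ be a separator, and let $A,B\subseteq Z$ be disjoint. If neither $Z\setminus A$ nor $Z\setminus B$ is a separator, then there is a path from $A$ to $B$ whose interior avoids $Z$.*

*Proof.* The graph $G'-(Z\setminus A)$ has an SCC with more than $N/2$ vertices. It meets $A$, because $Z$ is a separator. Similarly, $G'-(Z\setminus B)$ has such an SCC meeting $B$. The two components share a vertex $v$, which lies outside $Z$.

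Take a shortest path from $A$ to $v$ in the first component, followed by a shortest path from $v$ to $B$ in the second. This walk contains the required path. ∎

**Lemma 12.** *With $O(\log n)$ queries, we can reduce the number of paths in a path separator that has at least two. With $O(\log n)$ queries, we can also turn a one-path separator into a cycle separator.*

*Proof.* Choose two paths $P,Q$. By binary search, delete the longest suffix of $P$ that leaves a separator, and then the longest such prefix of $Q$. If either path disappears, we are done. Otherwise, neither the last vertex of $P$ nor the first vertex of $Q$ can be deleted. Lemma 11 gives a path from the former to the latter, and one query finds it. This joins $P$ and $Q$.

Given a single path, trim both ends in the same way. It does not disappear, since $G'$ is strongly connected. If more than one vertex remains, Lemma 11 closes it into a cycle. ∎

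### 5.2 Matching with exceptions

We next combine Theorem 4 with bit scaling [Gab85] to get exact optimality outside a small set.

**Lemma 13.** *Let $\mathcal B$ be a streamed bipartite multigraph with $N'\le2n$ vertices, $n^{O(1)}$ edges, integer costs $c(e)\in[0,n]$, and a known perfect matching. Suppose that $t\ge1$ left vertices are incident to all edges of nonzero cost.*

*With $\widetilde O(N')$ space and $\widetilde O(\sqrt{N'/t})$ passes, we can find a vertex set $X$ with $|X|\le t/(20\ell)$ and a minimum-cost perfect matching of $\mathcal B-X$.*

*Proof.* Let $W=120\ell^2$ and $c_i(e)=\lfloor c(e)/2^{\ell-i}\rfloor$. For $i=0,\dots,\ell$, we maintain a set $X$, a perfect matching $M$ of $\mathcal B-X$, and integer potentials $\pi$. The invariant is that $c_i(uv)\ge\pi_u+\pi_v$ on $\mathcal B-X$, with equality on $M$. For $i=0$, use the given matching, $X=\varnothing$, and $\pi=0$. For $i=\ell$, the invariant proves optimality.

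To advance from $i$ to $i+1$, let $d(uv)=c_{i+1}(uv)-2\pi_u-2\pi_v\ge0$. On $M$, this is at most $1$, and it is $0$ on edges of cost zero. Hence $d(M)\le t$.

Give the edges of $\mathcal B-X$ weights $w_e=\max\{0,1-d(e)/W\}$, so that $w(M)\ge|M|-t/W$. Theorem 4, with $\varepsilon=t/(W^2N')$, gives a matching $M'$ and a cover $y$ with $|y|\le w(M')+t/W^2$. Discard the edges of weight zero from $M'$.

We may assume that $Wy$ is integral. To see this, take $\alpha$ uniform in $[0,1)$, and replace $Wy_u$ by $\lceil Wy_u-\alpha\rceil$ on the left and $Wy_v$ by $\lfloor Wy_v+\alpha\rfloor$ on the right. The result is a cover, since each $Ww_e$ is an integer. Its expected size is $|y|$, so some $\alpha$ does not increase the size.

The slacks on $M'$ sum to at most $t/W^2$, so at most $t/W$ of them are nonzero. Also,
$$|M'|\ge w(M')\ge|y|-t/W^2\ge|M|-2t/W .$$
Let the new matching consist of the edges of $M'$ with zero slack. Add the at most $6t/W$ unmatched vertices to $X$.

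Replace $\pi_u$ by $2\pi_u+W-Wy_u$ on the left, and $\pi_v$ by $2\pi_v-Wy_v$ on the right. The new reduced cost of $uv$ is $d(uv)-W+W(y_u+y_v)$. It is nonnegative, and it is zero on the new matching. After $\ell$ steps, $|X|\le6\ell t/W=t/(20\ell)$. ∎

### 5.3 Halving the number of paths

**Lemma 14.** *Given a path separator with $k\ge20\ell$ paths, we can find one with at most $k/2$ paths using $\widetilde O(N)$ space, $\widetilde O(\sqrt{N/k})$ passes, and $O(\log^2n)$ queries.*

*Proof.* Let $t=\lfloor k/(20\ell)\rfloor$. Each path is either a *leader* or a *follower*, and initially all are followers. A leader has potential $1$. A follower with $j\ge1$ vertices has potential $1+\lfloor\log_2j\rfloor\le\ell$. The total potential starts at no more than $k\ell$.

We run rounds while there are more than $k/2$ paths. A round begins by promoting followers until there are exactly $t$ leaders, which does not increase the potential. More than $k/2-t\ge9\ell t$ followers remain. We show that the round lowers the potential by at least $t/2$, so there are $O(\ell^2)$ rounds.

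**The matching instance.** Let $Z$ be the current separator, and call the other vertices *free*. The *head* of a follower $Q$ consists of its first $\lceil|Q|/2\rceil$ vertices. The *depth* of a vertex on a leader is the number of vertices after it.

The left side of $\mathcal B$ has a vertex for each leader, a vertex $v^+$ for each free $v$, and as many *dummies* as there are followers. The right side has a vertex for each follower, a vertex $v^-$ for each free $v$, and a *sink* for each leader. The edges are as follows.

- Let $(a,b)$ be an edge of $G'$ such that $a$ is free or on a leader, and $b$ is free or in a head. It joins the left vertex representing $a$ to the right vertex representing $b$. Its cost is the depth of $a$, or zero if $a$ is free.
- Each $v^+$ is joined to $v^-$ at cost zero.
- Each leader $P$ is joined to its own sink at cost $|P|$.
- Each dummy is joined to every follower and every sink at cost zero.

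The last three kinds of edges contain a perfect matching. A pass over $\mathcal B$ can be simulated by one pass over the input. Apply Lemma 13 to obtain $X$ and $M$.

**Reading the matching.** Identify $v^+$ and $v^-$ with $v$, and direct the edges of $M$ not incident to dummies from left to right. All in-degrees and out-degrees are at most one. Any cycle consists of free vertices. We replace it by the edges $v^+v^-$, at the same cost.

Call $v$ *idle* if $v^+v^-\in M$. The other free vertices lie on maximal directed paths, which we call *chains*. We also count the maximal directed path from each leader as a chain. A chain starts at a leader or at a free vertex $v$ with $v^-\in X$. Its free vertices form a possibly empty path of $G'$, called its *connector*.

A leader is *good* if its chain ends at a follower or at its sink. Any other leader belongs to $X$, or its chain ends at some $v$ with $v^+\in X$. Hence at most $|X|$ chains are not chains of good leaders. Likewise, all but at most $t+|X|\le2t$ followers are matched to dummies.

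Let $Z^+$ be the union of $Z$ and all connectors. For each good leader, put into $A$ the vertices after the one at which its chain leaves it. If it is matched to its sink, put all its vertices into $A$. Let $B$ be the union of the heads of the followers matched to dummies.

We claim that there is no path from $A$ to $B$ whose interior avoids $Z^+$. Suppose that such a path leads from a good leader $P$ to a follower $Q$. Its interior vertices are idle. Make it the new chain of $P$, and make the old connector of $P$ idle. Rematch the dummy of $Q$ to the end of the old chain of $P$. This is a perfect matching of $\mathcal B-X$. The cost at $P$ has strictly decreased, and no other cost has changed, contradicting optimality.

By Lemma 11, one of $Z^+\setminus A$ and $Z^+\setminus B$ is a separator. One query identifies such a set.

**Case 1: $Z^+\setminus A$ is a separator.** Delete the good leaders matched to their sinks. Cut each other good leader where its chain leaves it. Append its connector, and then the follower that it enters, from the entry vertex onward. That follower keeps at most half of its vertices. Thus each good leader lowers the potential by at least one.

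The nonempty connectors of the other chains become followers. The net decrease is at least $t-|X|-\ell|X|\ge t/2$.

**Case 2: $Z^+\setminus B$ is a separator.** Delete the heads in $B$. Each deletion lowers the potential by at least one. The at most $2t$ nonempty connectors become followers. The net decrease is at least $(9\ell t-2t)-2\ell t\ge t/2$.

In either case, the new paths are disjoint and their union is the chosen separator. Each round uses one query and $\widetilde O(\sqrt{N/t})=\widetilde O(\sqrt{N/k})$ passes. ∎

*Proof of Lemma 8.* Start with $N$ one-vertex paths. Apply Lemma 14 while there are more than $\kappa$ paths. Then apply Lemma 12 at most $\kappa$ times. ∎

## 6 Streaming Certificate Construction

In this section we prove Theorem 4. We use the notation of Section 1.2, and $m$ denotes the number of edges. The following lemma is the main step. Its guarantee does not depend on $\Gamma$, which prevents losses from accumulating as $\varepsilon$ decreases.

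**Lemma 15 (Pushing).** *Suppose that we have an $(\varepsilon,\Gamma)$-certificate with $2\le\Gamma\le\operatorname{polylog}n$, and a multiset $S$ of stored edges with $N\le|S|\le\widetilde O(N)$. With $\widetilde O(N)$ space and $\widetilde O(\varepsilon^{-1/2})$ passes, we can store at most $N$ more edges and compute a cover $y'$, with $O(\log n)$ bits per entry, such that every admissible $z$ satisfies*
$$\sum_{e\in S}\frac{\varepsilon\,s_e(z)}{\varepsilon+s_e(y')}\le2\bigl(|z|-|y'|+5\varepsilon|S|\bigr).\tag{1}$$

### 6.1 Proof of Theorem 4

We first use Lemma 15 to improve the quality of a certificate.

**Lemma 16.** *There is a fixed $\Gamma_0=O(\log^2n)$ such that an $(\varepsilon,2\Gamma_0)$-certificate can be turned into an $(\varepsilon,\Gamma_0)$-certificate with high probability. This takes $\widetilde O(N)$ space and $\widetilde O(\varepsilon^{-1/2})$ passes.*

*Proof.* We build the new clusters in rounds, using the old certificate in every round. Let $E_j$ be the set of edges that have not been assigned a new cluster before round $j$. We stop when it is empty.

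In one pass, draw and store a multiset $S_j$ of $s=\lceil c_1N\log^2n\rceil$ independent uniform edges of $E_j$, where $c_1$ is a large constant. Apply Lemma 15 to $S_j$, obtaining a cover $y^j$. The *scale* of an edge in this round is the $\sigma\in\{\varepsilon,2\varepsilon,4\varepsilon,\dots\}$ with
$$\sigma\le\varepsilon+s_e(y^j)<2\sigma .$$
There are $J=O(\log n)$ possible scales.

For each scale $\sigma$, start with the partition $\{V\}$. Split a part $C$ into $T$ and $C\setminus T$ whenever $0<|T|\le|C|/2$ and fewer than $|T|$ sampled edges of scale $\sigma$ join the two sets. Charging the cut edges to $T$ shows that at most $N\log_2N$ are cut in total.

The final parts become clusters of scale $\sigma$. An edge of $E_j$ is assigned to a cluster of this round if that cluster has the edge's scale and contains both endpoints. At most $JN\log_2N\le s/2$ samples remain unassigned.

**Number of rounds.** The assignment rule is determined by $y^j$ and $J$ partitions, which take $O(N\log^2n)$ bits. Fix a rule that leaves more than $3/4$ of $E_j$ unassigned. By Hoeffding's inequality, it leaves at most $s/2$ samples unassigned with probability at most $e^{-s/8}$. A union bound over all rules gives $|E_{j+1}|\le\frac34|E_j|$ with high probability. Hence the number of rounds is $K=O(\log n)$.

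**The new certificate.** Let $y=\frac1K\sum_jy^j$, which is a cover. Each vertex lies in at most $JK$ clusters. An edge assigned to $C$ in round $j$ has
$$\sigma_C\le\varepsilon+s_e(y^j)\le K(\varepsilon+s_e(y)).$$
The assignment is computable from the stored covers and partitions. This proves Items 1 and 2 of Definition 5.

For a cluster $C$ of round $j$, let $S_C$ be the samples of that round assigned to it. Given $h\in\mathbb R^V$, let $c$ be a median of the values $\chi_vh_v$ on $C$. For $\lambda>0$, each of the sets $\{v\in C:\chi_vh_v>c+\lambda\}$ and $\{v\in C:\chi_vh_v<c-\lambda\}$ has at most $|C|/2$ vertices. So at least as many edges of $S_C$ leave it as it has vertices. Integrating over $\lambda$ gives
$$\operatorname{dev}_1(h,C)\le\sum_{uv\in S_C}|h_u+h_v| .$$

For $h=z-y$ with $z$ admissible, the term for $e$ is $|s_e(z)-s_e(y)|\le s_e(z)+s_e(y)$. Also, $1/\sigma_C\le2/(\varepsilon+s_e(y^j))$ for $e\in S_C$. Applying (1) to both $z$ and $y$ in every round, we obtain
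$$\sum_C\frac{\varepsilon}{\sigma_C}\operatorname{dev}_1(z-y,C)\le4\sum_j\bigl(|z|+|y|-2|y^j|+10\varepsilon s\bigr)=4K\bigl(|z|-|y|+10\varepsilon s\bigr).$$
This proves Item 3 for a suitable $\Gamma_0=O(\log^2n)$. ∎

*Proof of Theorem 4.* The all-ones cover, with the single cluster $V$ of scale $1$, is a $(1,\Gamma_0)$-certificate. By Definition 5, an $(\varepsilon',\Gamma_0)$-certificate is also an $(\varepsilon'/2,2\Gamma_0)$-certificate. We can therefore halve $\varepsilon'$ and apply Lemma 16 until $\varepsilon'\le\varepsilon/\Gamma_0$. This takes $\widetilde O(\varepsilon^{-1/2})$ passes and stores $\widetilde O(N)$ edges in total.

Let $M$ be a maximum-weight matching of the final stored graph $H$. By linear programming duality for bipartite matching, some admissible $z$ has $|z|=w(M)$. Item 3 of Definition 5 gives $|y|\le w(M)+\varepsilon N$. ∎

### 6.2 A smooth penalty

It remains to prove Lemma 15. Fix its certificate, with cover $y$, and let $E_C$ be the edges assigned to cluster $C$. Set
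$$\theta=\frac1{4\Gamma},\qquad\tau_C=\frac{\theta\sigma_C}{2\Gamma},\qquad q=\lceil\log_2(m+n)\rceil+2 .$$
Define the positive definite quadratic form
$$Q(h)=\|h\|_2^2+\sum_C\frac{\operatorname{dev}_2(h,C)}{\tau_C}.$$

For $\xi\in\mathbb R^V$, let $\nu_e=\max\{0,-s_e(\xi)\}$ be the *violation* of $e$. Summing squared violations would give curvature proportional to the degrees. We avoid this by letting each vertex choose its own tolerance. For $a\in(0,\infty)^C$, define
$$F_C(\xi,a)=\frac1q\sum_{e=uv\in E_C}\frac{(\nu_e/\tau_C)^{q+1}}{(a_u+a_v)^q}+\frac12\sum_{v\in C}(a_v-1)^2,$$
$$\Psi(\xi)=4\sum_C\tau_C\min_aF_C(\xi,a).$$

Within a cluster, write
$$t_e=\frac{\nu_e}{\tau_C(a_u+a_v)},\qquad L_v=\sum_{e\in E_C,\ e\ni v}t_e^{q+1}.$$
Then $\partial F_C/\partial a_v=a_v-1-L_v$, so the minimizer satisfies $a_v=1+L_v$. At the minimizer, let
$$x_e=4(1+1/q)\,t_e^q,\qquad r_v=\frac14\sum_{e\ni v}x_e\nu_e ,$$
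where the last sum ranges over all clusters.

**Lemma 17.** *The penalty has the following properties.*

1. *$\Psi$ is convex, $\partial\Psi/\partial\xi_v=-\sum_{e\ni v}x_e$, and $h^\top\nabla^2\Psi\,h\le32(q+1)Q(h)$.*
2. *Each $e=uv\in E_C$ satisfies $\nu_e\le2\tau_C+r_u+r_v$.*
3. *For $\xi\in[-1,2]^V$, the minimizers $a$ and the vectors $\nabla\Psi$ and $r$ can be computed to inverse-polynomial accuracy with $\widetilde O(N)$ space and $\operatorname{polylog}n$ passes. Each $x_e$ is then computable when $e$ arrives.*

*Proof.* **Item 1.** The function $(b,s)\mapsto b^{q+1}/s^q$ is convex and nondecreasing in $b\ge0$. Hence $F_C$ is jointly convex, and $\Psi$ is convex. Moreover, $F_C$ is twice continuously differentiable and strongly convex in $a$. By the implicit function theorem, the gradient of $\min_aF_C$ is the partial gradient in $\xi$, and its Hessian is at most the partial Hessian in $\xi$.

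In direction $h$, this partial Hessian equals
$$\frac{q+1}{\tau_C^2}\sum_{e=uv\in E_C}\frac{t_e^{q-1}(h_u+h_v)^2}{a_u+a_v}.$$
Considering $t\ge1/2$ and $t<1/2$ separately shows that $t^{q-1}\le4t^{q+1}+2^{1-q}$. Hence
$$\sum_{e\in E_C,\ e\ni v}t_e^{q-1}\le4L_v+1\le4a_v .$$
Also, $(h_u+h_v)^2\le2(\chi_uh_u-c)^2+2(\chi_vh_v-c)^2$ for every $c$. The partial Hessian is therefore at most $8(q+1)\operatorname{dev}_2(h,C)/\tau_C^2$. Multiply by $4\tau_C$ and sum over the clusters.

**Item 2.** Since $t\le1+t^{q+1}$,
$$\nu_e=\tau_C(a_u+a_v)t_e\le\tau_C(2+L_u+L_v)+\nu_et_e^q .$$
For each $f\in E_C$, the two tolerances at its endpoints sum to at least $2$, so $\tau_Ct_f^{q+1}\le\nu_ft_f^q/2$. Summing gives $\tau_CL_v\le r_v/2$. Finally, $\nu_et_e^q\le(r_u+r_v)/2$.

**Item 3.** We minimize all functions $F_C(\xi,\cdot)$ together. One pass evaluates any of the sums $L_v$ below for every cluster and vertex, using $O(\Gamma N)$ counters. Start with $a=1$ and alternate two steps.

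*Raising.* For all left vertices simultaneously, multiply $a_v$ by $1+1/q$ as long as $\partial F_C/\partial a_v\le0$ at the new value. Then do the same on the right. Vertices on one side share no edge, so $F_C$ does not increase.

The derivative is positive once $a_v\ge2+2\max_e\nu_e/\tau_C$. Thus the values stay polynomially bounded, and raising takes $O(q\log n)$ passes. The stopping rule gives
$$L_v\le(1+1/q)^{q+2}a_v\le8a_v .$$
Raising the right side preserves this bound on the left.

*Descending.* Replace $a$ by $a-\eta\nabla_aF_C$, where $\eta=1/(80q)$. Each new coordinate is at least $(1-\eta)a_v+\eta\ge1$. Along this step, the Hessian in a direction $h$ is at most
$$\|h\|_2^2+(1-\eta)^{-(q+2)}(q+1)\sum_{e=uv\in E_C}\frac{t_e^{q+1}(h_u+h_v)^2}{a_u+a_v}\le\bigl(1+32(q+1)\bigr)\|h\|_2^2\le\frac{\|h\|_2^2}{\eta},$$
where $t_e$ and $a$ take their values before the step. As $F_C$ is $1$-strongly convex in $a$, the objective gap shrinks by a factor of $1-\eta$.

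The initial gap is $2^{O(q\log n)}$, so $O(q^2\log n)$ alternations give inverse-polynomial accuracy. Numbers with $\operatorname{polylog}n$ bits suffice. At the minimizer, $t_e^{q+1}\le a_v\le n^{O(1)}$. Hence $x$ and $r$ have polynomially bounded derivatives with respect to $a$ and $\xi$, and are obtained to the same kind of accuracy. ∎

### 6.3 Proof of the pushing lemma

*Proof of Lemma 15.* Let $\mu=\theta\varepsilon/(4\Gamma^3)$, and let $\xi$ minimize
$$|\xi|-\varepsilon\sum_{e\in S}\ln\bigl(\varepsilon+s_e(\xi)\bigr)+\Psi(\xi)+\frac\mu2Q(\xi-y)$$
over the points of $[0,1]^V$ at which the logarithms are defined.

Apply Proposition 7 in the norm $\sqrt Q$, starting from $y$. The last two terms form $f$, which is $O(q)$-smooth and $\mu$-strongly convex by Lemma 17. The first two terms and the constraints form $g$. Both $g$ and $Q$ are stored, so only $\nabla\Psi$ requires passes. We thus find $\xi$ in $\widetilde O(\sqrt{q/\mu})=\widetilde O(\varepsilon^{-1/2})$ passes. We first analyze the exact minimizer, with its values $x,\nu,r$, and account for numerical errors at the end.

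**Storing edges.** In one more pass, we compute a nonnegative vector $\tilde x$ supported on a forest. It has the same sum as $x$ at every vertex, and $\langle w,\tilde x\rangle\ge\langle w,x\rangle$. To do so, insert the edges with their values $x_e$. Whenever an edge closes a cycle, shift value alternately around that even cycle, in a direction that does not lower the weight, until some value is zero.

Store the final forest in $H$. Every admissible $z$ now satisfies
$$\sum_ex_es_e(z)\ge\sum_e\tilde x_es_e(z)\ge0.\tag{2}$$

**The optimality condition.** Fix an admissible $z$, and let $\Delta=|z|-|y|+\Gamma\varepsilon N\ge0$. The entries of $z-y$ lie in $[-1,1]$, so $\operatorname{dev}_2(z-y,C)\le2\operatorname{dev}_1(z-y,C)$. Using $1/\tau_C=8\Gamma^2/\sigma_C$ and Item 3 of Definition 5, we get $Q(z-y)\le N+16\Gamma^3\Delta/\varepsilon$. Consequently,
$$\mu\langle\xi-y,z-\xi\rangle_Q\le\frac\mu4Q(z-y)\le\varepsilon N+\theta\Delta.\tag{3}$$

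The directional derivative of the objective at $\xi$ towards $z$ is nonnegative. That is,
$$\sum_{e\in S}\frac{\varepsilon\,(s_e(z)-s_e(\xi))}{\varepsilon+s_e(\xi)}+\sum_ex_e\bigl(s_e(z)-s_e(\xi)\bigr)\le|z|-|\xi|+\mu\langle\xi-y,z-\xi\rangle_Q .$$

Define
$$P=\sum_{e\in S}\frac{\varepsilon\,s_e(z)}{\varepsilon+s_e(\xi)}\ge0,\qquad\Lambda=\sum_ex_e\nu_e=-\sum_ex_es_e(\xi)=2|r| .$$
We have $s_e(\xi)/(\varepsilon+s_e(\xi))\le1$ for $e\in S$, and $N\le|S|$. So (2) and (3) give
$$P+\Lambda\le|z|-|\xi|+2\varepsilon|S|+\theta\Delta.\tag{4}$$

**Repairing the violations.** Set
$$y'_v=\min\{1,\ (1-\theta)\xi_v+\theta y_v+r_v+\varepsilon\}.$$
An edge with an endpoint of value $1$ is covered. For any other edge $e=uv\in E_C$, Item 2 of Lemma 17 and Item 2 of Definition 5 give
$$s_e(y')\ge-\nu_e+\theta s_e(y)+r_u+r_v+2\varepsilon\ge-2\tau_C+\theta\Bigl(\frac{\sigma_C}{\Gamma}-\varepsilon\Bigr)+2\varepsilon\ge0 .$$
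Thus $y'$ is a cover, and
$$|y'|\le(1-\theta)|\xi|+\theta|y|+\Lambda/2+\varepsilon N .$$

Multiply (4) by $1-\theta$, and use this inequality to eliminate $|\xi|$. We obtain
$$(1-\theta)P+\Bigl(\frac12-\theta\Bigr)\Lambda\le|z|-|y'|-\theta(|z|-|y|)+\theta\Delta+3\varepsilon|S|\le|z|-|y'|+4\varepsilon|S| .$$
The last step uses $\Delta-(|z|-|y|)=\Gamma\varepsilon N$ and $\theta\Gamma\le1$.

Finally, $y'\ge(1-\theta)\xi+\theta y$ coordinatewise and $y$ is a cover. Hence $\varepsilon+s_e(y')\ge(1-\theta)(\varepsilon+s_e(\xi))$. The left side of (1) is therefore at most $P/(1-\theta)$. Since $(1-\theta)^{-2}\le2$, this proves (1) with $4$ in place of $5$.

**Numerical errors.** We compute $\xi$, $x$, and $r$ to sufficiently small inverse-polynomial error. We can then output a vector with $O(\log n)$-bit entries that lies between $y'$ and $\min\{1,y'+\varepsilon/2\}$. It is a cover, its slacks are no smaller, and its size is larger by at most $\varepsilon N/2$. Building the forest from the approximate values of $x$ weakens (2) by at most $\varepsilon N/2$. The additional $\varepsilon|S|$ in (1) absorbs both errors. ∎

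## 7 Conclusion and AI Disclosure

We have shown that depth-first search in general directed graphs takes $n^{4/9+o(1)}$ semi-streaming passes. By Theorem 2, any polynomial improvement for computing reachability trees also improves this bound. However, our reduction would still need about $n^{1/3}$ passes even if reachability were free.

**Problem 18.** Can directed DFS be solved with $n^{o(1)}$ times as many passes as single-source reachability?

Our algorithm chooses the order in which out-neighbors are explored. The algorithm of [GJ26] for acyclic graphs can follow a prescribed order, and our result does not cover that version.

**AI Disclosure.** This manuscript, including its proofs, was produced by an AI system. It has not been refereed or formally verified.
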